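\documentclass[reqno,centertags,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\rbar}{\overline{\rho}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\gM}{\mathfrak M}
\newcommand{\gN}{\mathfrak N}
\newcommand{\gL}{\mathfrak L}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

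\begin{document}
\title[Serre weights for $\GL_n$ over ramified fields]
{Serre weights for $\GL_n$ over ramified fields: the lowest alcove}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p \geq 3$ and let $K/\Q_p$ be a finite extension of ramification index at least five. For every Serre weight in the closure of the lowest alcove, we determine explicitly which semisimple representations $G_K \to \GL_n(\Fpbar)$ have a crystalline lift of that weight. There is no genericity hypothesis and no upper bound on the ramification. The lifts can be taken potentially diagonalizable, so we obtain the weight part of Serre's conjecture for these weights, for polarized representations satisfying the usual hypotheses of automorphy lifting.
\end{abstract}
\maketitle

\section{Introduction}
Let $p \geq 3$ be a prime and $K$ a finite extension of $\Q_p$, with ramification index $e$, residue field $k$ of cardinality $q = p^f$, absolute Galois group $G_K$, and inertia group $I_K$. The weight part of Serre's conjecture predicts the weights of a mod $p$ automorphic Galois representation from its restrictions $\rbar: G_K \to \GL_n(\Fpbar)$ at the places over $p$. In this paper we give an explicit form of this prediction for semisimple $\rbar$ and weights in the closure of the lowest alcove, and we prove it when $e \geq 5$.

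\begin{definition}
A \emph{Serre weight} is an irreducible representation of $\GL_n(k)$ over $\Fpbar$.
\end{definition}

Every Serre weight has the form $F(\lambda)$, where the highest weight $\lambda$ consists of a vector $\lambda_\tau \in \Z^n$ for each $\tau: k \hookrightarrow \Fpbar$, with $0 \leq \lambda_{\tau,i} - \lambda_{\tau,i+1} \leq p-1$. We call $F(\lambda)$ \emph{small} if
$$ \lambda_{\tau,1} - \lambda_{\tau,n} \leq \max(0, p - n + 1) \quad \text{for all } \tau. $$
Thus the small weights are those in the closure of the lowest alcove, together with the one-dimensional weights. If $n = 2$, all weights are small.

Put $\eta = (n-1, \dots, 1, 0)$. Choose an embedding $\kappa_\tau: K \hookrightarrow \Qpbar$ above each $\tau$, set $h_{\kappa_\tau} = \lambda_\tau + \eta$, and set $h_\kappa = \eta$ for all the other embeddings. We call $h = (h_\kappa)$ a \emph{Hodge type lifting $F(\lambda)$}. A representation has type $h$ if its $\kappa$-labeled Hodge--Tate weights are the coordinates of $h_\kappa$; the cyclotomic character has weight $1$. Gee, Herzig, and Savitt \cite[\S 5.1, \S 7.1]{GHS} conjecture that the weights of a semisimple $\rbar$ are those for which it has a crystalline lift of type $h$. They also expect this condition to be independent of the choice of $h$ and to depend only on $\rbar|_{I_K}$.

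For $n = 2$, explicit lists of weights were proposed by Buzzard, Diamond, and Jarvis \cite{BDJ} when $e = 1$ and by Schein \cite{Sc} in general. The proof that they are correct was completed by Gee, Liu, and Savitt \cite{GLS2}. For larger $n$ and $e = 1$, Herzig's conjecture \cite{He} was proved for sufficiently generic $\rbar$ on unitary groups in \cite{LLLM1}, and Bhatt, Gee, and Kisin \cite{BGK} have recently proved weight elimination without genericity. For ramified $K$, weight elimination and the modularity of extremal weights are treated in \cite{LLLM2}, under genericity hypotheses which force $e$ to be small relative to $p$. When $n = 3$, Bartlett, Le Hung, and Levin \cite{BLL} allow any $K$ and describe the weights by means of Breuil--M\'ezard cycles, whose supports are not explicit.

Let $P \subset \R^n$ be the convex hull of the permutations of $\eta$. Our main result, Theorem \ref{main}, says that if $e \geq 5$ and $F(\lambda)$ is small, then a semisimple $\rbar$ has a crystalline lift of type $h$ exactly when $\rbar|_{I_K}$ can be written in terms of fundamental characters with exponents
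$$ \nu_\tau \in S_n \cdot (\lambda_\tau + \eta) + (e-1)P. $$
Moreover, the lift may then be taken to be a sum of induced characters. This proves the local expectations of \cite{GHS} just mentioned for small weights, in every dimension and for every semisimple $\rbar$. For one-dimensional weights, $e \geq 4$ is enough. The global consequence is Theorem \ref{global}. We prove nothing about the weights that are not small.

In Section 2 we define the set of weights and show that it has a second description in terms of induced characters. This rests on the fact that, for $m \geq 4$, every lattice point of $mP$ is a sum of $m$ vertices of $P$. In Section 3 we bound the reduction of an arbitrary crystalline representation of type $h$ and deduce the main results. The last section contains examples.

\section{A set of weights}
Fix a uniformizer $\pi$ of $K$. Let $k'/k$ be a finite extension inside the residue field of $\overline{K}$, and let $\pi'$ be a $(|k'|-1)$-th root of $\pi$. An embedding $\psi: k' \hookrightarrow \Fpbar$ gives the fundamental character $\omega_\psi(g) = \psi(g(\pi')/\pi')$ of $I_K$.

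Consider finite extensions $k_1, \dots, k_r$ of $k$ whose degrees $d_1, \dots, d_r$ add up to $n$. Suppose given an integer $\nu_{s,\psi}$ for each $s$ and each $\psi: k_s \hookrightarrow \Fpbar$, and put
$$ \theta_s = \prod_{\psi: k_s \hookrightarrow \Fpbar} \omega_\psi^{\nu_{s,\psi}}. $$
For each $\tau$ there are $n$ pairs $(s,\psi)$ with $\psi|_k = \tau$. We list the corresponding integers, in any order, as a vector $\nu_\tau \in \Z^n$.

\begin{definition}
These data form a \emph{presentation} of $\rbar: G_K \to \GL_n(\Fpbar)$ if
$$ \rbar^{ss}|_{I_K} \simeq \bigoplus_{s=1}^r \left( \theta_s \oplus \theta_s^q \oplus \cdots \oplus \theta_s^{q^{d_s - 1}} \right). $$
The presentation is \emph{primitive} if, for each $s$, the $d_s$ characters in the $s$-th summand are distinct.
\end{definition}

\begin{definition}
Let $W^?(\rbar)$ be the set of small weights $F(\lambda)$ for which $\rbar$ has a presentation satisfying
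\begin{equation} \label{recipe}
\nu_\tau \in S_n \cdot (\lambda_\tau + \eta) + (e-1)P \quad \text{for all } \tau.
\end{equation}
\end{definition}

Two highest weights give the same Serre weight when they differ by constant vectors $(c_\tau, \dots, c_\tau)$ with $\prod_\tau \omega_\tau^{c_\tau} = 1$. Adding these vectors to the $\nu_\tau$ does not change the $\theta_s$, so $W^?(\rbar)$ is well defined.

For $x, y \in \R^n$, write $x \preceq y$ if $x$ lies in the convex hull of the permutations of $y$. Equivalently, $x$ and $y$ have the same sum, and for every $i$ the sum of the $i$ smallest coordinates of $x$ is at least the corresponding sum for $y$. Thus (\ref{recipe}) can be checked by means of explicit inequalities.

We say that a crystalline representation is \emph{of induced form} if it is a direct sum of representations induced from crystalline characters of unramified extensions of $K$. It becomes a sum of characters over a finite extension, and so is potentially diagonalizable in the sense of \cite[\S 1.4]{BGGT}. We will use the following hypothesis on a small weight:
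\begin{equation} \tag{$\ast$}
e \geq 5, \quad \text{or} \quad e = 4 \text{ and } F(\lambda) \text{ is one-dimensional}.
\end{equation}

\begin{theorem} \label{induced}
Let $F(\lambda)$ be a small weight satisfying $(\ast)$, and let $h$ be any Hodge type lifting it. Then $F(\lambda) \in W^?(\rbar)$ if and only if there is a representation $\rho'$ of induced form and type $h$ such that $(\rbar')^{ss}|_{I_K} \simeq \rbar^{ss}|_{I_K}$.

If $\rbar$ is semisimple and has a primitive presentation satisfying $(\ref{recipe})$, then $\rho'$ can be chosen to lift $\rbar$.
\end{theorem}
\begin{proof}
Let $K_s/K$ be unramified with residue field $k_s$. The embeddings of $K_s$ into $\Qpbar$ correspond to the pairs $(\kappa, \psi)$ lying over a common $\tau$. By Lubin--Tate theory, any integers $h_{s,\kappa,\psi}$ are the labeled weights of a crystalline character $\chi_s$ of $G_{K_s}$. It is unique up to unramified twist, and its reduction restricts to $\theta_s$ on inertia, where $\nu_{s,\psi} = \sum_\kappa h_{s,\kappa,\psi}$. The $\kappa$-labeled weights of $\bigoplus_s \Ind_{G_{K_s}}^{G_K} \chi_s$ are the $h_{s,\kappa,\psi}$, as $(s,\psi)$ varies; see \cite[\S 7.1]{GHS}.

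For the first claim it therefore suffices to show that an integer vector $\nu_\tau$ satisfies (\ref{recipe}) if and only if it is a sum of permutations of the $e$ vectors $h_\kappa$ with $\kappa$ over $\tau$. Such a sum clearly satisfies (\ref{recipe}). The converse follows from Lemma \ref{perms} below. If $e \geq 5$, we apply it with $m = e-1$. If $e = 4$, then $\lambda_\tau$ is constant and $\nu_\tau - \lambda_\tau \in 4P$, and we apply it with $m = 4$.

Each irreducible summand of a semisimple $\rbar$ is induced from a character of an unramified extension. Its restriction to $I_K$ is a single orbit of characters under $\theta \mapsto \theta^q$, without multiplicity. So if the presentation is primitive, then $\rbar \simeq \bigoplus_s \Ind_{G_{K_s}}^{G_K} \overline{\chi}_s$ with $\overline{\chi}_s|_{I_K} = \theta_s$. After an unramified twist, $\chi_s$ lifts $\overline{\chi}_s$.
\end{proof}

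In the language of \cite[Def.~7.1.3]{GHS}, then, $W^?(\rbar)$ consists of the small obvious weights when $e \geq 5$. It remains to prove the lemma. The first step, which replaces permutations by arrays, is standard in the study of Borda scores \cite{DKNW}.

\begin{lemma} \label{perms}
If $m \geq 4$, then every $\nu \in \Z^n \cap mP$ is a sum of $m$ permutations of $\eta$.
\end{lemma}
\begin{proof}
An \emph{array} consists of $n$ rows of $m$ cells, filled with the values $0, \dots, n-1$ so that each value occurs $m$ times. Joining each row to the values in it gives an $m$-regular bipartite multigraph. By K\H{o}nig's theorem this is a union of $m$ perfect matchings, so the vector $(s_i)$ of row sums is a sum of $m$ permutations of $\eta$.

Fix an array minimizing $\sum_i |s_i - \nu_i|$, and suppose that the minimum is positive. Call the $i$-th row \emph{heavy} if $s_i > \nu_i$ and \emph{light} if $s_i < \nu_i$. Since $\sum s_i = \sum \nu_i$, there is a heavy row $r_0$.

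Consider a list of distinct rows beginning with $r_0$, in which every row except $r_0$ has one distinguished cell, called its \emph{inlet}. A row of the list \emph{offers} an integer $v \geq 0$ if it has a cell of value $v+1$ which is not its inlet. The list is a \emph{tree} if the value of each inlet is offered by an earlier row. Let $O(T)$ be the set of values offered by the rows of a tree $T$.

No tree contains a light row. Otherwise, start at that row, pass to an earlier row offering the value of its inlet, and continue until $r_0$ is reached. At each step exchange the value $v$ of the inlet with the value $v+1$ in the earlier row. The cells involved are distinct. The light row gains $1$, the row $r_0$ loses $1$, and the other row sums do not change. This contradicts minimality.

If $\Delta$ is a set of rows disjoint from $T$, let $R(T,\Delta)$ be the union of the $O(T')$ over all trees $T'$ that begin with $T$ and avoid $\Delta$. A \emph{gap} of a set $R$ of non-negative integers is an $a \geq 1$ such that $a \in R$ and $a - 1 \notin R$.

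We claim that $R_0 = R((r_0), \emptyset)$ has no gaps. Granting this, write $R_0 = \{0, \dots, l-1\}$ with $l \geq 0$, and let $J$ be the set of rows occurring in some tree. These rows contain every cell of value less than $l$ and no cell of value greater than $l$. So they hold the $m|J|$ smallest values of the array, and
$$ \sum_{i \in J} s_i = m \binom{|J|}{2} \leq \sum_{i \in J} \nu_i, $$
because $\nu \in mP$. This is impossible, since $J$ contains a heavy row and no light one. We prove the claim in three steps.

\smallskip
{\bf Step 1.} Let $\Gamma(T,\Delta)$ be the set of gaps of $R(T,\Delta)$ that lie in $O(T)$. If we extend $T$ or enlarge $\Delta$, keeping them disjoint, then $R(T,\Delta)$ can only shrink and $O(T)$ can only grow. Hence $\Gamma(T,\Delta)$ can only grow. Let $t(v)$ be the number of inlets of $T$ of value $v$, and put
$$ c(T,\Delta) = \sum_v \max(t(v) - 1, 0) - \# \{ a \in \Gamma(T,\Delta) : t(a) = 0 \}. $$
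Enlarging $\Delta$ does not increase $c$.

Suppose that $R(T,\Delta)$ has a gap $b \notin O(T)$. We construct an extension $T'$ of $T$, avoiding $\Delta$, such that
\begin{equation} \label{grow}
b \in \Gamma(T',\Delta) \quad \text{and} \quad c(T',\Delta) \leq c(T,\Delta).
\end{equation}
Take any extension that avoids $\Delta$ and offers $b$. Keep the first row that offers $b$, then the first row that offers the value of its inlet, and so on, stopping at a row whose inlet has its value in $O(T)$. Append the rows we have kept to $T$, in their original order, to obtain $T'$.

The inlet of the first new row raises $c$ by at most $1$. The other new inlets have distinct values outside $O(T)$, so they do not raise $c$. Finally, $b$ is a new element of $\Gamma$ and is not the value of any inlet, so it lowers $c$ by $1$. This proves (\ref{grow}). If $T = (r_0)$ and $\Gamma(T,\Delta)$ is empty, then the first inlet does not raise $c$ either, and $c(T',\Delta) \leq -1$.

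\smallskip
{\bf Step 2.} Call the pair $(T,\Delta)$ \emph{good} if
\begin{enumerate}
\item[(i)] $c(T,\Delta) \leq -1$;
\item[(ii)] $|\Delta| < |\Gamma(T,\Delta)|$;
\item[(iii)] each row of $\Delta$ has at most one cell with value in $R(T,\Delta)$.
\end{enumerate}
Suppose that $R_0$ has a gap. If some gap is offered by $r_0$, then $((r_0),\emptyset)$ is good. If not, Step 1 provides a good pair. Choose a good pair $(T,\Delta)$ for which $\Gamma = \Gamma(T,\Delta)$ has the largest possible cardinality $g$.

Call a row \emph{free} if it lies outside $T \cup \Delta$ and has a cell with value $a \in \Gamma$. For a free row $r$, put $R_r = R(T, \Delta \cup \{r\})$. It has two properties.
\begin{enumerate}
\item[(a)] The values of the other $m-1$ cells of $r$ lie outside $R_r$.
\item[(b)] Every gap of $R_r$ lies in $\Gamma$.
\end{enumerate}
If (a) failed for some cell, we could append $r$, with this cell as inlet, to an extension of $T$ avoiding $\Delta \cup \{r\}$. It would then offer $a - 1$, which is not in $R(T,\Delta)$. If (b) failed for a gap $b$, we would add $r$ to $\Delta$ and, if $b \notin O(T)$, extend $T$ as in (\ref{grow}). The new pair would have at least $g+1$ elements in its set $\Gamma$, and it would be good, condition (iii) for $r$ being (a). This contradicts the choice of $g$.

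Since $\Gamma \subset O(T) \subset R_r$, property (a) shows that a free row has exactly one cell with value in $\Gamma$. We call its other cells \emph{spare}.

\smallskip
{\bf Step 3.} There are $mg$ cells with values in $\Gamma$. Those in $T$ are inlets, because $a - 1$ is not offered for $a \in \Gamma$. Their number is $\sum_{a \in \Gamma} t(a) \leq g + c(T,\Delta) \leq g - 1$. By (ii) and (iii), at most $g-1$ lie in $\Delta$. So there are at least $(m-2)g + 2$ free rows, each with $m-1$ spare cells.

The set $\{0, \dots, n-1\} \setminus \Gamma$ is a union of at most $g+1$ intervals. Suppose that distinct free rows $r, r'$ have spare cells with values $z < z'$ in the same interval. Appending $r'$ to $T$ shows that $z' - 1 \in R_r$, whereas $z \notin R_r$ by (a). Hence $R_r$ has a gap strictly between $z$ and $z'$, contrary to (b).

The spare cells with values in a given interval therefore either lie in a single row or all have the same value. In both cases there are at most $m$ of them. We obtain
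$$ (m-1)\big( (m-2)g + 2 \big) \leq m(g+1). $$
But $(m-1)(m-2) > m$ and $2(m-1) > m$ for $m \geq 4$. This contradiction proves the claim.
\end{proof}

\section{A theorem on crystalline lifts}
Let $\rho: G_K \to \GL_n(\cO)$ be semistable. Here $\cO$ is the ring of integers of a sufficiently large finite extension $E/\Q_p$, with uniformizer $\varpi$ and residue field $\F$. Let $h_\kappa \in \Z^n$ be the $\kappa$-labeled weights of $\rho$ in decreasing order, and assume for now that they are non-negative. Label the embeddings of $k$ as $\tau_j$, for $j \in \Z/f\Z$, so that $\tau_{j+1}^p = \tau_j$.

We recall what we need about the contravariant Breuil--Kisin module $\gM = \bigoplus_j \gM_j$ of $\rho$. Each $\gM_j$ is free of rank $n$ over $\cO[[u]]$, and $\varphi: \gM_{j-1} \to \gM_j$ is $\cO$-linear and semilinear for $u \mapsto u^p$. Let $\gL_j \subset \gM_j$ be the $\cO[[u]]$-span of $\varphi(\gM_{j-1})$. For $\kappa$ over $\tau_j$, put $z_\kappa = u - \kappa(\pi)$, so that $\cO[[u]] = \cO[[z_\kappa]] \subset E[[z_\kappa]]$. Let
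$$ S = \Big\{ \sum_{i \geq 0} a_i \frac{u^i}{\lfloor i/e \rfloor !} : a_i \in \cO, \ a_i \to 0 \Big\} $$
be Breuil's ring. It maps to $E[[z_\kappa]]$ by Taylor expansion.
\begin{enumerate}
\item[(K1)] A power of $\prod_{\kappa | \tau_j} z_\kappa$ kills $\gM_j/\gL_j$. Over $E[[z_\kappa]]$, the elementary divisors of $\gL_j \subset \gM_j$ have exponents $h_\kappa$.
\item[(K2)] Suppose that $\rho$ is crystalline, and let $D = \bigoplus_j D_j$ be the filtered $\varphi$-module of its dual. There are $\varphi$-equivariant identifications $\gL_j \otimes S[1/p] = D_j \otimes_E S[1/p]$, under which
$$ \gM_j \otimes E[[z_\kappa]] = \sum_i z_\kappa^{-i} \, \Fil^i_\kappa D_j \otimes_E E[[z_\kappa]]. $$
\item[(K3)] In the situation of (K2), let $\nabla = 1 \otimes d/du$ on $D_j \otimes S[1/p]$. Then $u \nabla$ preserves $\gL_j \otimes S$.
\end{enumerate}
For (K1) and (K2), see \cite[\S 1.2]{Ki} and \cite[\S 3.2]{Li1}; the decomposition by embeddings is in \cite[\S 2]{GLS2}. Property (K3) is Liu's theorem that $S \otimes_\varphi \gM$ is stable under the monodromy operator when $p > 2$, for arbitrary $K$ and arbitrary weights \cite[\S 2.4]{Li2}. See also \cite[\S 4]{GLS1}.

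Put $M_j = \gM_j/\varpi$ and $\cE_j = M_j[1/u]$. For $\F[[u]]$-lattices $\Lambda, \Lambda'$ in the same $\F((u))$-vector space, we write $\inv(\Lambda,\Lambda') = (a_1, \dots, a_n)$ if $\Lambda$ has a basis $(y_i)$ such that $(u^{a_i} y_i)$ is a basis of $\Lambda'$. This vector is defined up to permutation.

Our first lemma separates one embedding from the others. The method is that of \cite{GLS2}, where the weights at the other embeddings lie in $\{0,1\}$. Intermediate lattices of this kind are also used in \cite{BLL}.

\begin{lemma} \label{lattice}
Fix $j$, and let all sums over embeddings be taken over those above $\tau_j$.
\begin{enumerate}
\item If $L$ is the $\F[[u]]$-span of $\varphi(M_{j-1})$, then $\inv(M_j, L) \preceq \sum_\kappa h_\kappa$.
\item Suppose that $e \geq 2$, that $\rho$ is crystalline, and that $\mu = h_\kappa$ satisfies $\mu_1 - \mu_n \leq p$. Then $M_{j-1}$ has a basis $(m_i)$ such that the lattice $N = \bigoplus_i \F[[u]] \, u^{-\mu_i} \varphi(m_i)$ satisfies
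$$ \inv(M_j, N) \preceq \sum_{\kappa' \neq \kappa} h_{\kappa'}. $$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $C$ be a matrix of the inclusion $\gL_j \subset \gM_j$. By (K1), each $i \times i$ minor of $C$ is divisible by $z_\kappa$ raised to the sum of the $i$ smallest coordinates of $h_\kappa$. The $z_\kappa$ are distinct primes of $\cO[[u]]$, so the minor is divisible by the product of these powers. For $i = n$ it equals this product, up to a unit. Reducing modulo $\varpi$ gives (1).

For (2), write $z = z_\kappa$. Choose a basis $\mathbf m$ of $\gM_{j-1}$, viewed as a row vector, and define $B$ by $\nabla \varphi(\mathbf m) = \varphi(\mathbf m) B$. Since $D_j = \varphi(D_{j-1})$, a basis of $D_j$ has the form $\varphi(\mathbf m) Y$ with $Y \in \GL_n(E[[u^p]])$. Hence $B = -Y' Y^{-1}$ is divisible by $u^{p-1}$. Together with (K3), this shows that the entries of $B$ have the form
$$ \sum_{i \geq p} a_i \frac{u^{i-1}}{\lfloor i/e \rfloor !}, \qquad a_i \in \cO. $$
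Expand this in powers of $z$. For $l \leq p-2$, the contribution of the $i$-th term to the coefficient of $z^l$ has valuation at least
$$ \frac{i-p+1}{e} - v_p(\lfloor i/e \rfloor !). $$
This number is positive. That is clear if $i < ep$. If $i \geq ep \geq 2p$, then $(i-p+1)/e > i/(2e) \geq v_p(\lfloor i/e \rfloor !)$. Thus $B = \sum_l B_l z^l$ with $B_0, \dots, B_{p-2} \in \varpi M_n(\cO)$.

Let $Z = \sum_l Z_l z^l$ solve $Z' = -BZ$ with $Z_0 = 1$. The recursion
$$ (l+1) Z_{l+1} = - \sum_{i=0}^{l} B_i Z_{l-i} $$
shows that $Z_1, \dots, Z_{p-1} \in \varpi M_n(\cO)$. So the truncation $Z^\flat = \sum_{l < p} Z_l z^l$ lies in $\GL_n(\cO[[u]])$ and is congruent to $1$ modulo $\varpi$.

The vectors $\varphi(\mathbf m) Z$ are horizontal, and hence form a basis of $D_j$. As $\GL_n(\cO)$ acts transitively on full flags in $E^n$, there is a $\gamma \in \GL_n(\cO)$ such that $\varphi(\mathbf m) Z \gamma$ is adapted to $\Fil_\kappa$. By (K2), $\varphi(\mathbf m) Z \gamma z^{-\mu}$ is then a basis of $\gM_j \otimes E[[z]]$, where $z^{-\mu}$ is the diagonal matrix with entries $z^{-\mu_i}$. Now $\gamma^{-1} Z^{-1} Z^\flat \gamma \equiv 1 \bmod z^p$ and $\mu_1 - \mu_n \leq p$, so that
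$$ z^{\mu} \gamma^{-1} Z^{-1} Z^\flat \gamma z^{-\mu} \in \GL_n(E[[z]]). $$
Therefore $\varphi(\mathbf m) Z^\flat \gamma z^{-\mu}$ is also a basis of $\gM_j \otimes E[[z]]$.

Let $\gN \subset \gL_j[1/z]$ be its $\cO[[u]]$-span. Since $\cO[[z]][1/z] \cap E[[z]] = \cO[[z]]$, we have $\gL_j \subset \gN \subset \gM_j$. The inclusion $\gN \subset \gM_j$ is an isomorphism over $E[[z]]$, and has exponents $h_{\kappa'}$ over $E[[z_{\kappa'}]]$ for $\kappa' \neq \kappa$. The argument for (1) now gives $\inv(M_j, \gN/\varpi) \preceq \sum_{\kappa' \neq \kappa} h_{\kappa'}$. Finally, $\gN/\varpi$ has basis $\varphi(\mathbf m \gamma) u^{-\mu}$, so we take $(m_i)$ to be the reduction of $\mathbf m \gamma$.
\end{proof}

Next we replace each lattice by its lattice of leading terms. This is an elementary form of a degeneration used by Chen and Nie \cite{CN} and in \cite{BGK}.

A Jordan--H\"older series of $\rbar$ gives an increasing filtration of the \'etale $\varphi$-module $\cE = \bigoplus_j \cE_j$. Each graded piece $\gr_s \cE$ corresponds to an irreducible representation $\Ind_{G_{K_s}}^{G_K} \overline{\chi}_s$, where $K_s/K$ is unramified of some degree $d_s$, with residue field $k_s$. Label the embeddings of $k_s$ as $\psi_b$, for $b \in \Z/d_s f\Z$, so that $\psi_{b+1}^p = \psi_b$ and $\psi_b|_k = \tau_b$. By the standard description of characters and their inductions (see \cite[\S 3]{GLS2} and \cite{Ba}), $\gr_s \cE$ has an $\F((u))$-basis of vectors $w_b \in \gr_s \cE_b$ such that
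\begin{equation} \label{monomial}
\varphi(w_{b-1}) \in \F^\ast u^{\nu_b} w_b, \qquad \theta_s := \overline{\chi}_s|_{I_K} = \prod_b \omega_{\psi_b}^{\nu_b}.
\end{equation}
We suppress $s$ from the notation for $w_b$ and $\nu_b$. Replacing each $w_b$ by $u^{t_b} w_b$ changes $\nu_b$ to $\nu_b + p t_{b-1} - t_b$ and preserves (\ref{monomial}). For any such choice, the $\nu_b$ form a primitive presentation of $\rbar$.

Define rational numbers $x_b$ by $p x_{b-1} = \nu_b + x_b$. Solving these equations gives $\theta_s = \omega_{\psi_b}^{(|k_s| - 1) x_b}$ and $x_{b+f} \equiv q x_b \bmod \Z$. Since the $d_s$ conjugates of $\theta_s$ are distinct, the $x_b$ with $b \equiv j \bmod f$ are distinct modulo $\Z$. Give the \emph{monomial} $u^t w_b$ the degree $t + x_b$. Then the monomials of $\gr_s \cE_j$ have distinct degrees, and $\varphi$ multiplies degrees by $p$.

Given a non-zero $y \in \cE_j$, take the first step $s$ of the filtration that contains $y$. Let $\ini(y)$ be the monomial of least degree occurring in the image of $y$ in $\gr_s \cE_j$. Then $\ini(uy) = u \cdot \ini(y)$, and $\ini(\varphi y) = \varphi(\ini(y))$ up to a scalar. If several elements have distinct leading monomials, then the leading monomial of their sum is one of these. For a lattice $\Lambda \subset \cE_j$, the leading monomials of its elements are exactly the monomials of a lattice
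$$ \ini(\Lambda) = \bigoplus \F[[u]] \, u^{t_b} w_b \subset \bigoplus_s \gr_s \cE_j. $$
We rescale the $w_b$ so that $\ini(M_j) = \bigoplus \F[[u]] \, w_b$ for every $j$. This fixes a primitive presentation $\nu$ of $\rbar$.

\begin{lemma} \label{leading}
Let $\Lambda, \Lambda'$ be lattices in $\cE_j$.
\begin{enumerate}
\item If $\Lambda' \subset \Lambda$, then $\dim_\F \Lambda/\Lambda' = \dim_\F \ini(\Lambda)/\ini(\Lambda')$.
\item $\inv(\ini(\Lambda), \ini(\Lambda')) \preceq \inv(\Lambda, \Lambda')$.
\item Let $(m_i)$ be a basis of $M_{j-1}$, let $\mu \in \Z^n$ have coordinates differing by at most $p$, and let $N = \bigoplus_i \F[[u]] \, u^{-\mu_i} \varphi(m_i)$. Then $\inv(\ini(M_j), \ini(N)) = \nu_{\tau_j} - \mu'$ for some permutation $\mu'$ of $\mu$.
\end{enumerate}
\end{lemma}
\begin{proof}
The filtrations by $s$ and by degree have one-dimensional graded pieces. So both sides of (1) count the monomials that lead an element of $\Lambda$ but no element of $\Lambda'$.

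For (2), let $a = \inv(\Lambda,\Lambda')$ and $a' = \inv(\ini(\Lambda),\ini(\Lambda'))$. For $t \in \Z$, the dimension of $\Lambda/(\Lambda \cap u^{-t}\Lambda')$ is $\sum_i \max(a_i - t, 0)$. Since $\ini(\Lambda \cap u^{-t} \Lambda') \subset \ini(\Lambda) \cap u^{-t} \ini(\Lambda')$, part (1) gives
$$ \sum_i \max(a_i' - t, 0) \leq \sum_i \max(a_i - t, 0), $$
with equality for $t$ sufficiently negative. Thus $a$ and $a'$ have the same sum. Taking $t$ to be the $l$-th largest coordinate of $a$, we find that the sum of the $l$ largest coordinates of $a'$ is at most the corresponding sum for $a$. Hence $a' \preceq a$.

For (3), multiplying $N$ by a power of $u$, we may assume that the integers $a_i = -\mu_i$ lie in $[0,p]$. Sorting powers of $u$ by their exponents modulo $p$, we get
$$ N = \bigoplus_{l=0}^{p-1} u^l \varphi(\Lambda_l), \qquad \Lambda_l = u M_{j-1} + \sum_{a_i \leq l} \F m_i. $$
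The leading monomials of the $l$-th summand have the form $u^t w_b$ with $t \equiv \nu_b + l \bmod p$. Different summands thus have no leading monomial in common, and the leading monomials of $N$ are precisely those of the summands.

By (1), $\ini(\Lambda_l)$ is spanned by $u \cdot \ini(M_{j-1})$ and the $w_{b-1}$ for $b$ in a set $X_l$ of cardinality $\#\{ i : a_i \leq l \}$. The sets $X_l$ increase with $l$. Let $a_b'$ be the least $l$ such that $b \in X_l$, or $p$ if there is none. Then $(a_b')$ is a permutation of $(a_i)$, and $\ini(N) = \bigoplus \F[[u]] \, u^{\nu_b + a_b'} w_b$.
\end{proof}

\begin{proposition} \label{bound}
Let $\rho: G_K \to \GL_n(\Zpbar)$ be semistable, with labeled weights $h_\kappa$ in decreasing order. Then $\rbar$ has a primitive presentation with the following properties for every $\tau$.
\begin{enumerate}
\item $\nu_\tau \preceq \sum_{\kappa | \tau} h_\kappa$.
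\item Suppose that $e \geq 2$ and $\rho$ is crystalline. If $\kappa$ lies over $\tau$ and $h_{\kappa,1} - h_{\kappa,n} \leq p$, then some permutation $\mu'$ of $h_\kappa$ satisfies
$$ \nu_\tau - \mu' \preceq \sum_{\kappa' | \tau, \ \kappa' \neq \kappa} h_{\kappa'}. $$
\end{enumerate}
\end{proposition}
\begin{proof}
Twisting by the cyclotomic character adds $1$ to all weights and $e$ to all exponents of a presentation. So we may assume that the weights are non-negative. Take the presentation fixed above, and let $\tau = \tau_j$. If $N$ is the lattice of Lemma \ref{lattice}(2), then Lemma \ref{leading} gives
$$ \nu_\tau - \mu' = \inv(\ini(M_j), \ini(N)) \preceq \inv(M_j, N) \preceq \sum_{\kappa' | \tau, \ \kappa' \neq \kappa} h_{\kappa'}. $$
This is (2). The same argument with $\mu = 0$ and Lemma \ref{lattice}(1) gives (1).
\end{proof}

\begin{theorem} \label{main}
Let $\rbar: G_K \to \GL_n(\Fpbar)$ be continuous and semisimple, and let $F(\lambda)$ be a small weight. Suppose that $e \geq 5$, or that $e = 4$ and $F(\lambda)$ is one-dimensional. For any Hodge type $h$ lifting $F(\lambda)$, the following are equivalent.
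\begin{enumerate}
\item $\rbar$ is the semisimplified reduction of a crystalline representation of type $h$.
\item $F(\lambda) \in W^?(\rbar)$.
\item $\rbar$ has a crystalline lift of type $h$ and of induced form.
\end{enumerate}
If $F(\lambda)$ is one-dimensional, then ``crystalline'' may be replaced by ``semistable'' in $(1)$.
\end{theorem}
\begin{proof}
Clearly (3) implies (1). Assume (1), and take the primitive presentation of Proposition \ref{bound}. We check (\ref{recipe}) for each $\tau$. If $\lambda_\tau$ is not constant, then the coordinates of $\lambda_\tau + \eta$ differ by at most $p$, and we apply part (2) of the proposition to $\kappa_\tau$. If $\lambda_\tau$ is constant, then part (1), which requires only semistability, gives $\nu_\tau - \lambda_\tau \in eP$. By Lemma \ref{perms} this vector is a sum of $e$ permutations of $\eta$, and (\ref{recipe}) follows. Thus (1) implies (2), and it does so with a primitive presentation.

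Now assume (2). The given presentation need not be primitive. However, Theorem \ref{induced} provides a crystalline $\rho'$ of type $h$ whose semisimplified reduction agrees with $\rbar$ on $I_K$. Applying the previous paragraph to $\rho'$, we obtain a primitive presentation satisfying (\ref{recipe}), and this is also a presentation of $\rbar$. The last assertion of Theorem \ref{induced} gives (3).
\end{proof}

Condition (2) involves only $F(\lambda)$ and $\rbar|_{I_K}$. So the existence of a crystalline lift depends neither on the choice of $h$ nor on the unramified twists of the summands of $\rbar$.

We turn to the global statement, using the terminology of \cite{BGGT}. Let $F$ be an imaginary CM field with maximal totally real subfield $F^+$. Let $\Sigma$ be a finite set of finite places of $F^+$, containing those over $p$, all of which split in $F$. Choose a place $\tilde v$ of $F$ over each $v \in \Sigma$. We assume that $p > 2(n+1)$ and $\zeta_p \notin F$. Let $\overline r: G_F \to \GL_n(\Fpbar)$ be continuous and let $\chi$ be an algebraic character of $G_{F^+}$, such that:
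\begin{itemize}
\item $(\overline r, \overline\chi)$ is polarized, unramified outside $\Sigma$, and potentially diagonalizably automorphic;
\item $\overline r|_{G_{F(\zeta_p)}}$ is irreducible.
\end{itemize}

For each $v | p$, let $\sigma_v$ be a small weight for $F_{\tilde v}$. A small weight is the entire reduction of the corresponding algebraic representation \cite[II.5.6]{Ja}, so we can define automorphy of this weight in characteristic zero. We say that $\overline r$ is \emph{automorphic of weight $(\sigma_v)$} if it lifts to the Galois representation of a regular algebraic cuspidal polarized automorphic representation of $\GL_n(\mathbb A_F)$, and this lift is crystalline at each $\tilde v | p$, of a Hodge type lifting $\sigma_v$.

\begin{theorem} \label{global}
Under the assumptions above, suppose that for every $v | p$ the representation $\overline r|_{G_{F_{\tilde v}}}$ is semisimple and $\sigma_v$ satisfies $(\ast)$. Then $\overline r$ is automorphic of weight $(\sigma_v)$ if and only if $\sigma_v \in W^?(\overline r|_{G_{F_{\tilde v}}})$ for all $v | p$.
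\end{theorem}
\begin{proof}
Necessity follows from Theorem \ref{main}. For sufficiency we use \cite[Thm.~4.4.1]{BGGT}. Its input is a lift $\rho_v$ of $\overline r|_{G_{F_{\tilde v}}}$ for each $v \in \Sigma$, potentially diagonalizable with distinct labeled weights when $v | p$. Under our assumptions, it produces a regular algebraic cuspidal polarized automorphic lift of $\overline r$ whose restriction at each $\tilde v$ connects to $\rho_v$.

For $v \nmid p$, take the restriction of any automorphic lift of $\overline r$. For $v | p$, take the lift of Theorem \ref{main}(3). A representation that connects to a crystalline one is crystalline with the same labeled weights, so the resulting lift has the required weight.
\end{proof}

\begin{remark}
The necessity of the condition does not use semisimplicity. For weights in the closure of the lowest alcove it holds for all $e \geq 2$, by Proposition \ref{bound}(2). Beyond this, the lower bound on $e$ enters only through Lemma \ref{perms}.
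\end{remark}

\section{Examples}
\subsection{Dimension two}
Write $\lambda_\tau = (w_\tau + k_\tau - 2, w_\tau)$ with $2 \leq k_\tau \leq p+1$. The lattice points of $(e-1)P$ are the $(\delta, e-1-\delta)$ with $0 \leq \delta \leq e-1$. So (\ref{recipe}) says that, in some order,
$$ \nu_\tau = (w_\tau + k_\tau - 1 + \delta_\tau, \ w_\tau + e - 1 - \delta_\tau). $$
These are the exponents in Schein's recipe \cite[\S 2]{Sc}. Lemma \ref{perms} is trivial for all $m$ in this case, so our argument recovers the semisimple case of the local theorem of \cite{GLS2} for every $e \geq 2$.

\subsection{Dimension three}
Let $K$ be totally ramified of degree $4$, with $p \geq 11$, and take the trivial weight. The polytope $4P$ has $61$ lattice points, namely the triples of integers in $[0,8]$ with sum $12$. Up to order they are listed below, where $210$ stands for $(2,1,0)$.

\medskip
\begin{center}
\begin{tabular}{|c|l||c|l|} \hline
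$\nu$ & four permutations & $\nu$ & four permutations \\ \hline\hline
$(8,4,0)$ & $210, 210, 210, 210$ & $(6,5,1)$ & $210, 210, 210, 021$ \\ \hline
$(8,3,1)$ & $210, 210, 210, 201$ & $(6,4,2)$ & $210, 210, 210, 012$ \\ \hline
$(8,2,2)$ & $210, 210, 201, 201$ & $(6,3,3)$ & $210, 210, 201, 012$ \\ \hline
$(7,5,0)$ & $210, 210, 210, 120$ & $(5,5,2)$ & $210, 210, 120, 012$ \\ \hline
$(7,4,1)$ & $210, 210, 201, 120$ & $(5,4,3)$ & $210, 210, 102, 021$ \\ \hline
$(7,3,2)$ & $210, 210, 210, 102$ & $(4,4,4)$ & $210, 210, 012, 012$ \\ \hline
$(6,6,0)$ & $210, 210, 120, 120$ & & \\ \hline
\end{tabular}
\end{center}
\medskip

Let $\omega$ and $\omega_3$ be fundamental characters of levels $1$ and $3$. By Theorem \ref{main}, a sum of three characters has a crystalline lift with all labeled weights $(2,1,0)$ if and only if its restriction to inertia is $\omega^a \oplus \omega^b \oplus \omega^c$ for one of these $13$ triples. This includes the triple $(4,4,4)$, for which inertia acts by scalars.

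An irreducible $\rbar$ has such a lift if and only if $\rbar|_{I_K}$ contains $\omega_3^{a + bp + cp^2}$ for one of the $60$ non-constant ordered triples. Cyclic rotations give conjugate characters, so there are exactly $20$ such representations up to unramified twist.

\subsection{Fewer summands}
Some lower bound on $m$ is needed in Lemma \ref{perms}. For $m = 1$ it fails at $(1,1,1)$. For $m = 2$ it fails at $(7,7,7,3,3,3) \in 2P$. Indeed, suppose that this vector is $x + y$, where $x$ and $y$ are permutations of $\eta$. In the three coordinates where $x$ is even, $y$ is odd, so these coordinates of $x+y$ add up to $(0+2+4) + (1+3+5) = 15$. But any three of them add up to $9$, $13$, $17$, or $21$. In fact, recognizing sums of two permutations is NP-complete \cite{YHL}. The count in Step 3 does not decide the case $m = 3$.

\begin{thebibliography}{LLLM2}
\bibitem[BGGT]{BGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
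\bibitem[Ba]{Ba} R. Bartlett, \emph{Inertial and Hodge--Tate weights of crystalline representations}, arXiv:1811.10260.
\bibitem[BLL]{BLL} R. Bartlett, B. V. Le Hung, and B. Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A. Dotto, arXiv:2604.17466.
\bibitem[BGK]{BGK} B. Bhatt, T. Gee, and M. Kisin, \emph{Reduction modulo $p$ of crystalline Galois representations via $\mu_p$-equivariance}, arXiv:2607.08660.
\bibitem[BDJ]{BDJ} K. Buzzard, F. Diamond, and F. Jarvis, \emph{On Serre's conjecture for mod $\ell$ Galois representations over totally real fields}, Duke Math. J. 155 (2010).
\bibitem[CN]{CN} M. Chen and S. Nie, \emph{Connectedness of Kisin varieties associated to absolutely irreducible Galois representations}, J. Reine Angew. Math. 785 (2022).
\bibitem[DKNW]{DKNW} J. Davies, G. Katsirelos, N. Narodytska, and T. Walsh, \emph{Complexity of and algorithms for Borda manipulation}, arXiv:1105.5667.
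\bibitem[GHS]{GHS} T. Gee, F. Herzig, and D. Savitt, \emph{General Serre weight conjectures}, J. Eur. Math. Soc. 20 (2018).
\bibitem[GLS1]{GLS1} T. Gee, T. Liu, and D. Savitt, \emph{The Buzzard--Diamond--Jarvis conjecture for unitary groups}, J. Amer. Math. Soc. 27 (2014).
\bibitem[GLS2]{GLS2} T. Gee, T. Liu, and D. Savitt, \emph{The weight part of Serre's conjecture for $\GL(2)$}, Forum Math. Pi 3 (2015).
\bibitem[He]{He} F. Herzig, \emph{The weight in a Serre-type conjecture for tame $n$-dimensional Galois representations}, Duke Math. J. 149 (2009).
\bibitem[Ja]{Ja} J. C. Jantzen, \emph{Representations of algebraic groups}, 2nd ed., Amer. Math. Soc., 2003.
\bibitem[Ki]{Ki} M. Kisin, \emph{Crystalline representations and $F$-crystals}, in Algebraic geometry and number theory, Progr. Math. 253, Birkh\"auser, 2006.
\bibitem[LLLM1]{LLLM1} D. Le, B. V. Le Hung, B. Levin, and S. Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).
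\bibitem[LLLM2]{LLLM2} D. Le, B. V. Le Hung, B. Levin, and S. Morra, \emph{Extremal weights and a tameness criterion for mod $p$ Galois representations}, arXiv:2206.06442.
\bibitem[Li1]{Li1} T. Liu, \emph{On lattices in semi-stable representations: a proof of a conjecture of Breuil}, Compos. Math. 144 (2008).
\bibitem[Li2]{Li2} T. Liu, \emph{Lattices in filtered $(\varphi,N)$-modules}, J. Inst. Math. Jussieu 11 (2012).
\bibitem[Sc]{Sc} M. M. Schein, \emph{Weights in Serre's conjecture for Hilbert modular forms: the ramified case}, Israel J. Math. 166 (2008).
\bibitem[YHL]{YHL} W. Yu, H. Hoogeveen, and J. K. Lenstra, \emph{Minimizing makespan in a two-machine flow shop with delays and unit-time operations is NP-hard}, J. Sched. 7 (2004).
\end{thebibliography}

\end{document}
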